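# Soliton resolution for large nonlinear waves under the null condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pointwise behavior at late times of large solutions to semilinear wave systems in three space dimensions whose quadratic part is the classical null form $\partial^\alpha\phi\,\partial_\alpha\phi$. Outside a set of times of density zero, every bounded solution is a sum of finitely many well-separated traveling waves and an error that tends to zero uniformly. We assume no symmetry, smallness, conservation law or nondegeneracy. The result is sharp: we construct a system and a bounded solution for which the exceptional set of times cannot be removed. On nonstationary asymptotically flat backgrounds we describe the part of the solution that escapes to spatial infinity, without assuming local energy decay.

## 1. Introduction

Small solutions of wave equations with the null condition are global and decay. Looi and Tohaneanu [LT] proved the rate $\langle t+r\rangle^{-1}\langle t-r\rangle^{-1}$ on a wide class of nonstationary backgrounds. This paper asks what replaces decay when the solution is large.

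A large solution may blow up, and it may contain traveling waves. The soliton resolution conjecture predicts that, once an a priori bound excludes blow-up, traveling waves are the only obstruction to decay. We prove a version of this statement for a general class of systems.

Section 2 fixes notation and states the theorems. Section 3 treats regions of small energy. Sections 4, 5 and 6 study solutions that do not radiate. Section 7 proves the main theorem, and Section 8 shows that it is sharp.

### 1.1. Statement of the result

Let $\Box=-\partial_t^2+\Delta$ on $\mathbb R^{1+3}$. We consider $\mathbb R^m$-valued solutions of
$$\Box\phi=F(\phi,\partial\phi).\tag{1.1}$$
Here $F$ is smooth, and for some constants $\Gamma^I_{JK}=\Gamma^I_{KJ}$ it satisfies, near the origin,
$$F^I(\phi,\partial\phi)=\Gamma^I_{JK}\,\partial^\alpha\phi^J\partial_\alpha\phi^K+O\big(|\phi||\partial\phi|^2+|\partial\phi|^3+|\phi|^5\big).\tag{1.2}$$
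Away from the origin $F$ is arbitrary. The class contains wave maps into any compact manifold and their analogues for non-metric connections. One may add arbitrary cubic terms in $\partial\phi$ and any potential vanishing to sixth order. A typical member has no conserved quantity and is not Lorentz invariant.

Theorem 2.1 says that a bounded solution satisfies
$$\phi(t,x)=\sum_{j=1}^{J(t)}Q_{j,t}(x-x_j(t))+o_{L^\infty}(1),\qquad |x_i(t)-x_j(t)|\to\infty\quad(i\ne j),$$
as $t\to\infty$ outside a set of density zero. Each $Q_{j,t}$ is the profile of a traveling wave that moves slower than light.

Since no monotonicity formula is available, the proof uses recurrence. Averaging the translates of $\phi$ gives a translation invariant measure on eternal solutions. We show that almost every such solution keeps its energy inside a cone strictly narrower than the light cone. It then has a complete asymptotic expansion at spatial infinity.

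Translations act on this expansion by unipotent maps, and a recurrent orbit of a unipotent group must have a nontrivial stabilizer. So some timelike derivative of the solution vanishes to infinite order at infinity. A Carleman estimate shows that this derivative is zero.

### 1.2. History

Small data global existence under the null condition is due to Christodoulou [C] and Klainerman [K]. For variable coefficients and sharp decay rates see [LT], [LO] and the references there.

For large solutions without symmetry, the main results concern the focusing energy-critical equation. Duyckaerts, Jia, Kenig and Merle [DJKM] proved resolution along one sequence of times. In three dimensions, Chen, Holmer and Shen [CHS1] recently obtained it along a subsequence of every sequence. They also proved the conjecture of [DKM] that solutions with the compactness property are traveling waves, and showed in [CHS2] that the profiles need not converge.

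These works allow concentration of scales and give convergence in the energy norm, and our theorem does neither. They treat one scalar Hamiltonian equation, and the starting point of [DJKM] is a Morawetz identity for its energy-momentum tensor. For a general class of Schrödinger equations, Tao [T] obtained a compact attractor without identifying its elements. We know of no earlier resolution theorem without symmetry for derivative nonlinearities in three dimensions, or for systems with no conserved energy.

Several of our tools have antecedents.

- Nonradiative solutions are studied in [CDKM] and [CL].
- Alexakis and Schlue [AS] combined expansions at infinity with unique continuation to show that time-periodic vacuum spacetimes are stationary near infinity.
- Our Carleman weight uses the shifted hyperboloids of Alexakis, Schlue and Shao [ASS].
- The self-improving tail bound of Section 4 is in the spirit of [HL].
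- The asymptotics of the dual Radon transform in Section 5 are of the kind studied in [S].
- Playing recurrence against unipotence is the idea of Furstenberg's proof of the Borel density theorem [F].

## 2. Notation and statement of the main theorem

### 2.1. Notation

We write $X=(t,x)$, $r=|x|$, $\partial=(\partial_t,\nabla)$ and $S=t\partial_t+r\partial_r$. The symbols $\partial^k$ and $\nabla^k$ denote all derivatives of order $k$. Translations are written $\tau_X\phi=\phi(\cdot+X)$. In $L^qL^p$ the first exponent refers to time.

### 2.2. Bounded solutions and solitons

A smooth solution is *bounded* if $\phi(t)\in L^6$ and there are $\delta>0$ and constants $A_k$ such that
$$\sup_t\big(\|\partial\phi(t)\|_{\dot H^{-\delta}}+\|\partial\phi(t)\|_{H^k}\big)\le A_k\qquad\text{for all }k.\tag{2.1}$$
We may assume $\delta\le1/10$. The first norm allows tails of size $1/r$. By the equation, all space-time derivatives of a bounded solution are bounded.

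Let $\mathcal K$ be the set of solutions on all of $\mathbb R^{1+3}$ that satisfy (2.1) with the given constants. It is compact in $C^\infty_{loc}$. A *soliton* is a nonzero element of $\mathcal K$ of the form $Q(x-\ell t)$ with $|\ell|<1$. Implicit constants may depend on $F$, $\delta$ and the $A_k$.

### 2.3. Statement of the main theorem

**Theorem 2.1 (Main theorem).** *Assume (1.2), and let $\phi$ be a bounded solution of (1.1) for $t\ge0$. There is a set $\mathcal E\subset[0,\infty)$ with $|\mathcal E\cap[0,T]|=o(T)$ for which the following hold.*

*(i) If $t_n\to\infty$, $t_n\notin\mathcal E$ and $x_n\in\mathbb R^3$, then every $C^\infty_{loc}$ limit of $\tau_{(t_n,x_n)}\phi$ is zero or a soliton.*

*(ii) For $t\notin\mathcal E$ there are an integer $0\le J(t)\lesssim1$, solitons with profiles $Q_{j,t}$ and velocities $\ell_{j,t}$, and points $x_j(t)$ with the following properties. As $t\to\infty$ outside $\mathcal E$, we have $|x_i(t)-x_j(t)|\to\infty$ for $i\neq j$, and for every $k$*
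$$\Big\|\phi(t)-\sum_{j}Q_{j,t}(\cdot-x_j(t))\Big\|_{W^{k,\infty}}+\Big\|\partial_t\phi(t)+\sum_{j}\ell_{j,t}\cdot\nabla Q_{j,t}(\cdot-x_j(t))\Big\|_{W^{k,\infty}}\to0 .$$

In particular, if the system has no solitons, every bounded solution tends to zero uniformly outside $\mathcal E$. Also, (i) shows that a nonzero bounded solution that is periodic up to a spatial translation is a soliton. Thus no system in our class has a bounded breather.

**Theorem 2.2 (Sharpness).** *There are a system satisfying (1.2) and a bounded solution for which (i) and (ii) fail if $\mathcal E$ is empty. The velocity of one of its solitons has a whole segment of limit points.*

The next result applies to the operators of [LT], with no local energy decay hypothesis.

**Theorem 2.3 (Variable coefficients).** *Let $P$ be a second order operator such that the coefficients of $P-\Box$ tend to zero as $|x|\to\infty$, uniformly in $t$. Assume (1.2). Let $\phi$ solve $P\phi=F(\phi,\partial\phi)$ for $t\ge0$, satisfy (2.1), and have all space-time derivatives bounded. For every $\varepsilon>0$ there is a set $\mathcal E$ of upper density at most $\varepsilon$ such that (i) holds for all sequences with $|x_n|\to\infty$.*

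**Remark 2.4.** We do not treat the null forms $\partial_\alpha\phi^J\partial_\beta\phi^K-\partial_\beta\phi^J\partial_\alpha\phi^K$, unless their coefficients vanish at the origin. We also do not claim that the error in (ii) is asymptotic to a free wave.

### 2.4. Removing the quadratic term

Choose a diffeomorphism of $\mathbb R^m$ that equals $\phi-\frac12\Gamma(\phi,\phi)$ near zero and is the identity outside a small ball. It transforms (1.1) into a system satisfying (1.2) with $\Gamma=0$, and it preserves traveling waves. It also preserves (2.1), with new constants, because $|\phi||\partial\phi|\in L^{3/2}\cap L^2\subset\dot H^{-\delta}$.

When studying $\mathcal K$ we therefore assume $\Gamma=0$. Give $\phi$ weight one and $\partial\phi$ weight two. Then (1.2) says that all Taylor terms of $F$ of weight at most four vanish. Hence $F$ is a finite sum of terms
$$c(\phi,\partial\phi)\,\phi^5,\qquad c(\phi,\partial\phi)\,\phi^3\partial\phi,\qquad c(\phi,\partial\phi)\,\phi(\partial\phi)^2,\qquad c(\phi,\partial\phi)\,(\partial\phi)^3,\tag{2.2}$$
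with $c$ smooth. We abbreviate $F(\phi,\partial\phi)$ to $F$.

## 3. Bounds in regions of small energy

Set $\epsilon=\delta/8$ and
$$\frac1q=\frac12-\epsilon,\qquad\frac1p=\epsilon,\qquad\frac1{\tilde q}=1-2\epsilon,\qquad\frac1{\tilde p}=\frac12+2\epsilon .$$
The pairs $(q,p)$ and $(\tilde q',\tilde p')$ are wave admissible, and they cost $1-2\epsilon$ and $4\epsilon$ derivatives respectively. The Strichartz estimates [KT] therefore give
$$\|(\psi,\partial\psi)\|_{L^qW^{1,p}}+\|\partial\psi\|_{L^\infty L^2}\lesssim\|\partial\psi(t_0)\|_{\dot H^{-2\epsilon}\cap H^2}+\|\Box\psi\|_{L^{\tilde q}W^{3,\tilde p}}.\tag{3.1}$$

Let $U$ be $\mathbb R^3$, a half-space, or the exterior of a ball of radius at least one. Its domain of dependence is
$$\mathcal D=\mathcal D(U,t_0)=\{(t,x):\overline B(x,|t-t_0|)\subset U\}.$$

**Lemma 3.1.** *There is $\mu_0>0$ with the following property. If $\phi\in\mathcal K$ and $\mu:=\|\partial\phi(t_0)\|_{L^2(U)}\le\mu_0$, then*
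$$\|\partial\phi\|_{L^\infty L^2(\mathcal D)}\lesssim\mu,\qquad\|(\phi,\partial\phi)\|_{L^qW^{1,p}(\mathcal D)}\lesssim\mu^{3/4},\qquad\|F\|_{L^{\tilde q}W^{3,\tilde p}(\mathcal D)}\lesssim\mu^{3/2}.$$
*If $U=\{x\cdot\omega>a\}$ and $t_0=0$, then the energy of $\phi(t)$ in $\{x\cdot\omega>a+t\}$ tends to zero as $t\to+\infty$.*

*Proof.* Extend the data from $U$ by finitely many reflections, rescaled to the radius in the case of a ball. The map that restricts and then extends is bounded on $\dot H^s$ for $-1/2<s\le1$ and on the higher order spaces in (2.1), uniformly in $U$. The extended data have energy norm $O(\mu)$, and their gradient is bounded in $\dot H^{-\delta}\cap H^8$. By interpolation, the data norm in (3.1) is $O(\mu^{3/4})$.

Consider a term of $\nabla^jF$ with $j\le3$. By (2.2), it contains two factors among $\phi$, $\partial\phi$, $\nabla\partial\phi$ such that the product of the remaining factors is bounded in $L^2$ by (2.1). For $\phi^5$ the remaining factors are placed in $L^6$. Hence, on each time slice of $\mathcal D$,
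$$\|F(t)\|_{W^{3,\tilde p}}\lesssim\|(\phi,\partial\phi)(t)\|_{W^{1,p}}^2 .$$

Extend $F$ from these slices by reflection. Let $\psi$ solve the linear wave equation with the extended data and source. Then $\psi=\phi$ in $\mathcal D$.

Let $Z(T)$ be the $L^qW^{1,p}$ norm of $(\phi,\partial\phi)$ on $\mathcal D\cap\{|t-t_0|\le T\}$. It is finite and continuous in $T$. Since $\tilde q=q/2$, estimate (3.1) gives $Z\lesssim\mu^{3/4}+Z^2$. The last two bounds follow by continuity. The first follows because the free part of $\psi$ has energy norm $O(\mu)$ and the Duhamel part has energy norm $O(\mu^{3/2})$.

Finally, $\psi$ converges in energy to a free wave as $t\to\infty$. For a free wave with data in $C_c^\infty$, the gradient is $O(1/t)$ and its support meets $\{x\cdot\omega>a+t\}$ in a set of volume $O(t)$. Its energy there tends to zero, and the general case follows by density. ∎

**Corollary 3.2.**

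*(a) Every nonzero $\phi\in\mathcal K$ has $\inf_t\|\partial\phi(t)\|_{L^2}>0$.*

*(b) Every soliton has $\|\partial\phi(0)\|_{L^2}>\mu_0$.*

*(c) The set $\mathcal Q$ consisting of zero and the solitons is closed in $\mathcal K$.*

*Proof.* For (a) and (b) take $U=\mathbb R^3$. For (b), note that a soliton is not in $L^qL^p$.

A limit of solitons is a traveling wave with $|\ell|\le1$. If $|\ell|=1$, its energy in $\{x\cdot\ell>a+t\}$ is constant in time. If the wave is nonzero, we can choose $a$ so that this energy is small and positive. This contradicts Lemma 3.1. ∎

## 4. Pointwise bounds for confined solutions

We call $\phi\in\mathcal K$ *confined* if, for some $\kappa_0\in[1/2,1)$,
$$\int_{|x|\ge\kappa_0|t|}|\partial\phi(t,x)|^2\,dx\to0\qquad\text{as }t\to\pm\infty .$$
In Sections 4–6 we fix a confined solution $\phi$, and constants may depend on it. Define
$$f_\kappa(X)=|x|^2-\kappa^2t^2,\qquad\Omega(\kappa,\lambda)=\{f_\kappa\ge\lambda^2\},\qquad\mu(\kappa,\lambda)=\|\partial\phi\|_{L^\infty L^2(\Omega(\kappa,\lambda))}.$$
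Since $t\mapsto\partial\phi(t)$ is continuous in $L^2$, we have $\mu(\kappa_0,\lambda)\to0$ as $\lambda\to\infty$.

### 4.1. The radiation profile

Let $\mathcal Rf(s,\omega)=\int_{x\cdot\omega=s}f$ be the Radon transform, and set
$$G(t;u,\omega)=\partial_u\Big[\mathcal R\big((\partial_t-\omega\cdot\nabla)\phi(t)\big)(t-u,\omega)\Big].$$
This is the translation representation of Lax and Phillips [LP]. The map from $(\phi,\partial_t\phi)(t)$ to $G(t)$ is a multiple of a unitary map from $\dot H^1\times L^2$ onto $L^2(\mathbb R\times\mathbb S^2)$. For a free wave, $G$ is independent of $t$, and the wave equals $c\int_{\mathbb S^2}G(t-x\cdot\omega,\omega)\,d\omega$. For our solution,
$$\partial_tG=-\partial_u[\mathcal RF(t)(t-u,\omega)].$$

A free wave with compactly supported data lives within bounded distance of the cone $|x|=|t|$. Confinement therefore implies that $G(t)\rightharpoonup0$ as $t\to\pm\infty$. Hence, in the weak sense,
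$$G(t_0)=G_+[F]=G_-[F],\qquad G_\pm[f]:=\int_{t_0}^{\pm\infty}\partial_u[\mathcal Rf(s)(s-u,\omega)]\,ds.\tag{4.1}$$
We may thus follow each light ray in whichever time direction takes it away from the region where $\phi$ is large. Below, $\kappa$ stays in a compact subset of $[\kappa_0,1)$.

**Lemma 4.1.** *Let $\lambda\ge1$, $0<d\le1$, $L=\lambda/d$ and $|t_0|\le L$. There is a cutoff $\chi(s,y)$, supported in $\Omega(\kappa,\lambda/2)\cap\{|y|\ge|s|-3L\}$ and satisfying $|\nabla^j\chi|\lesssim d^{-2j}L^{-j}$, such that for all $k\geq 0$*
$$\|\nabla^k\partial\phi(t_0)\|_{L^2(f_\kappa\ge\lambda^2)}\lesssim d^{-C_k}\Big(L^{-k-5\delta}+\sum_{j\le k}L^{j-k}\|\nabla^j(\chi F)\|_{N}\Big).$$
*Here $N$ is either $L^1L^2$ or $L^{\tilde q}W^{3,\tilde p}$.*

*Proof.* Put $u_0=(1-\kappa^2)t_0$. Choose a smooth partition $1=\beta_+(u)+\beta_-(u)$, adapted to the scale $cd^2L$, with $\beta_\pm$ supported in $\{\pm(u-u_0)\le cd^2L\}$. The small constant $c$ is fixed below. By (4.1),
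$$G(t_0)=\beta_+G_+[F]+\beta_-G_-[F].$$
The right side involves $F$ only in $\{|y|\ge|s|-2L\}$. Let $\chi_1$ be a smooth function of $(|s|-|y|)/L$ that equals one on this set and vanishes for $|y|\le|s|-3L$. Let $\chi_0$ be a smooth function of $f_\kappa/\lambda^2$ that vanishes for $f_\kappa\le\lambda^2/4$ and equals one for $f_\kappa\ge\lambda^2/2$. Set $\chi=\chi_0\chi_1$. We may replace $F$ by $\chi F+F_c$, where $F_c=(1-\chi_0)\chi_1F$.

Spatial derivatives act on profiles as $-\omega\,\partial_u$. Thus the energy estimate, or (3.1), bounds the contribution of $\chi F$ by the stated sum.

The term $F_c$ is supported where $Y=(s,y)$ satisfies $|Y|\lesssim L$ and $f_\kappa(Y)\le\lambda^2/2$. We have $|F|\lesssim|\partial\phi|^2+|\phi|^5$ and $\phi(t)\in\dot H^{1-\delta}\subset L^{6/(1+2\delta)}$. Hölder's inequality gives
$$\|F_c\|_{L^1(\mathbb R^{1+3})}\lesssim L^{3/2-5\delta}.\tag{4.2}$$

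The free wave with profile $\beta_\pm G_\pm[F_c]$ is a multiple of $\int_{\pm(s-t_0)>0}K_\pm(X,Y)F_c(Y)\,dY$, where
$$K_\pm=\int_{\mathbb S^2}\big[\beta_\pm(u_Y)\delta_0'(\Theta)-\beta_\pm'(u_Y)\delta_0(\Theta)\big]\,d\omega,\qquad u_Y=s-y\cdot\omega,\quad\Theta=t-x\cdot\omega-u_Y,$$
and $\delta_0$ is the Dirac mass.

Fix $X=(t_0,x)\in\Omega(\kappa,\lambda)$, and put $h=s-t_0$ and $e=y-x-h\omega$. Then $|e|^2=\Theta^2+|\nabla_\omega\Theta|^2$. We claim that on the support of the integrand
$$|e|\gtrsim d^2(L+|x|).\tag{4.3}$$
This is clear if $|x|\gg L$. Otherwise use the identity
$$f_\kappa(Y)=f_\kappa(t_0,x+e)+2h(u_0-u_Y)+(1-\kappa^2)h^2 .$$
Our choice of $\beta_\pm$ gives $h(u_0-u_Y)\ge-Ccd^2L^2$. Hence
$$\lambda^2/2\ge\lambda^2-CL|e|-Ccd^2L^2.$$
Since $\lambda=dL$, this proves (4.3) when $c$ is small.

The $j$-th derivatives of $\beta_\pm(u_Y)$ in $\omega$ are $O(d^{-2j})$, and those of $\Theta$ are $O(L+|x|)$. Using (4.3) and integrating by parts in $\omega$, we obtain
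$$|\nabla_x^k\partial_XK_\pm|\lesssim d^{-C_k}L^{-1}(L+|x|)^{-2-k}.$$
The $L^2_x$ norm of the right side is $O(d^{-C_k}L^{-3/2-k})$. Together with (4.2), this finishes the proof. ∎

### 4.2. An initial rate of decay

**Proposition 4.2.** *For every $\kappa\in(\kappa_0,1)$ we have $\mu(\kappa,\lambda)\lesssim\lambda^{-2\delta}$.*

*Proof.* We first show that, if $\lambda\ge4$ and $\mu(\kappa,\lambda/4)\le\mu_0$, then
$$\mu(\kappa+d,\lambda)\le Cd^{-C}\big(\lambda^{-5\delta}+\mu(\kappa,\lambda/4)^{3/2}\big).\tag{4.4}$$

At time $t_0$, the set $\Omega(\kappa+d,\lambda)$ is contained in $\Omega(\kappa,\lambda_*)$, where $\lambda_*^2=\lambda^2+dt_0^2$. Apply Lemma 4.1 with $k=0$ and $L=\lambda_*/d\ge|t_0|$.

The support of $\chi$ is covered by $O(d^{-2})$ domains $\mathcal D(U_i,s_i)$, where $U_i$ is the interior of the slice of $\Omega(\kappa,\lambda_*/4)$ at time $s_i$. Indeed, for $|s|\lesssim L$ the boundaries of $\Omega(\kappa,\lambda_*/2)$ and $\Omega(\kappa,\lambda_*/4)$ are at distance $\gtrsim d^2L$. So times $s_i$ spaced by a small multiple of $d^2L$ suffice there. The two domains with $s_i=\pm CL$ cover the rest. Lemma 3.1 now gives (4.4).

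Fix $\kappa>\kappa_0$ and a large $\lambda$. Put
$$n_*=\lceil3\log\log\lambda\rceil,\qquad\lambda_0=4^{-n_*}\lambda\ge\lambda^{1/2},\qquad a_n=\mu\big(\kappa-2^{-n}(\kappa-\kappa_0),\,4^n\lambda_0\big).$$
As long as $a_n\le\mu_0$, estimate (4.4) gives
$$a_{n+1}\le B^{n+1}(\lambda_0^{-5\delta}+a_n^{3/2}),$$
with $B\geq 1$ independent of $\lambda$. For $b_n=4B^{2n+6}a_n$ and $n<n_*$ it follows that
$$b_{n+1}\le\max(b_n^{3/2},\lambda^{-2\delta}).$$
For large $\lambda$ we have $b_0\le\min(1/2,\mu_0)$, so the iteration continues up to $n_*$. Since $(3/2)^{n_*}\gg\log\lambda$, we conclude that $\mu(\kappa,\lambda)\le b_{n_*}\le\lambda^{-2\delta}$. ∎

### 4.3. Derivative bounds

**Proposition 4.3.** *Let $\sigma_0=(1+\delta)/2$. For every $\kappa\in(\kappa_0,1)$ and every $k$,*
$$|\partial^k\phi|\lesssim r^{-\sigma_0-k}\qquad\text{for }r\ge\max(1,\kappa|t|).$$

*Proof.* Write $\Phi=(\phi,\partial\phi)$ and $C^R_\kappa=\{R\le r\le2R,\ r\ge\kappa|t|\}$. Let $s_k$ be the supremum of the numbers $s$ such that, for every $\kappa>\kappa_0$,
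$$\|\nabla^k\partial\phi\|_{L^\infty L^2(C^R_\kappa)}+\|\nabla^k\Phi\|_{L^\infty L^6(C^R_\kappa)}+\|\nabla^k\Phi\|_{L^2L^\infty(C^R_\kappa)}=O(R^{-s}).$$

All derivatives of $\Phi$ are bounded. So mollification in $x$ at scale $R^{-\eta}$, by a kernel with sufficiently many vanishing moments, changes these functions by any prescribed negative power of $R$. Consequently, taking further spatial derivatives or increasing the spatial Lebesgue exponent costs only an arbitrarily small power of $R$. We use this freely. In particular, $s_{k+1}\ge s_k$.

Proposition 4.2 and the Sobolev inequality on the exterior of a ball bound the first two norms for $k=0$. For the third, cover $C^R_\kappa$ by boundedly many domains as in Lemma 3.1. That lemma and Hölder's inequality in time bound the norm by $R^{\epsilon-3\delta/2}$. Hence $s_0\ge\delta$.

We show by induction that $s_k\ge k+\delta$. Suppose this holds for all $j<k$, and let $\sigma=\min(k+3\delta,s_k+2\delta)$.

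In each term of $\nabla^jF$, put two factors in $L^2L^\infty$. Put one factor $\nabla^i\partial\phi$ in $L^\infty L^2$ or, for the first term in (2.2), three factors in $L^\infty L^6$. Put any other factors in $L^\infty$. There are always at least three factors, so for every $\eta>0$
$$\|\nabla^jF\|_{L^1L^2(C^R_\kappa)}\lesssim R^{-j-3\delta+\eta}\quad(j<k),\qquad\|\nabla^kF\|_{L^1L^2(C^R_\kappa)}\lesssim R^{-\sigma+\eta}.$$
By the monotonicity of $s_j$, the last bound also holds with more derivatives.

Apply Lemma 4.1 with $d$ fixed, $\lambda\sim R$ and $N=L^1L^2$, and sum over dyadic regions. Together with the Sobolev inequality, this shows that the first two norms defining $s_k$ are $O(R^{-\sigma+\eta})$.

For the third norm, let $\psi$ be $\nabla^k\phi$ multiplied by a cutoff adapted to a slight enlargement of $C^R_\kappa$. The bounds just obtained give $\|\Box\psi\|_{L^1H^2}\lesssim R^{-\sigma+\eta}$. For any $q_1\in(2,\infty)$, the Strichartz and Hölder inequalities give
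$$\|(\psi,\partial\psi)\|_{L^2L^\infty}\lesssim R^{1/2-1/q_1}\|\Box\psi\|_{L^1H^2}.$$
Letting $q_1\to2$ we find $s_k\ge\min(k+3\delta,s_k+2\delta)$. Hence $s_k\ge k+3\delta$, which closes the induction.

Sobolev embedding at scale $R$ now proves the proposition for derivatives involving at most one $\partial_t$. The others follow from the equation, since $5\sigma_0\ge\sigma_0+2$. ∎

## 5. The iteration at spatial infinity

Let $D=\{r\ge|t|\}$. Let $\mathcal O^\sigma$ be the class of smooth functions on $D\cap\{r\ge1\}$ such that $|\partial^kv|\lesssim_kr^{-\sigma-k}$ for all $k$. By Proposition 4.3, $\phi\in\mathcal O^{\sigma_0}$.

### 5.1. Two linear lemmas

**Lemma 5.1.** *Suppose $v\in\mathcal O^0$ and $|v|\lesssim\eta^{-C}r^{-\sigma}$ in $\{|t|\le(1-\eta)r\}$, for all $0<\eta<1$. Then $v\in\mathcal O^{\sigma'}$ for all $\sigma'<\sigma$. If the $\mathcal O^0$ bounds hold in a wider cone, then the $\mathcal O^{\sigma'}$ bounds hold in $\{r\ge\max(1,|t|-1)\}$.*

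*Proof.* Fix a point $X$ with $r$ large, and let $h=r^{-\nu}$. Let $B$ be the ball of radius $hr/10$ centered at $X+h(0,x)$. On $B$ we have $|v|\lesssim h^{-C}r^{-\sigma}$.

The segments from $X$ to $B$ stay in the region where the $\mathcal O^0$ bounds hold. So on $B$ the function $v$ is within $O(h^M)$ of its Taylor polynomial of degree $M$ at $X$. Bounding the coefficients of this polynomial by its size on $B$ gives
$$|\partial^kv(X)|\lesssim(hr)^{-k}\big(h^{-C}r^{-\sigma}+h^M\big),\qquad k\le M.$$
Choose $\nu$ small and then $M$ large. ∎

**Lemma 5.2.** *Let $w$ be smooth on $\mathbb R^{1+3}$, with $w\in\mathcal O^\sigma$ and $\Box w\in\mathcal O^{\sigma'+2}$. Assume $0<\sigma<\sigma'$ and $\sigma'\notin\mathbb Z$. Then*
$$\tilde w:=\prod_{1\le j<\sigma'}(S+j)\,w\in\mathcal O^{\sigma''}\qquad\text{for all }\sigma''<\sigma'.$$

*Proof.* Let $v$ be a first derivative of $w$. For $s\ge|t|$ the plane $\{x\cdot\omega=s\}$ at time $t$ lies in $D$. Define there
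$$g(t,s,\omega)=\mathcal R(\Delta v(t))(s,\omega).$$
Then $g$ and its derivatives tend to zero as $s\to\infty$, and
$$(\partial_s^2-\partial_t^2)g=\mathcal R(\Delta\Box v)=O(\langle s\rangle^{-\sigma'-3}).$$

Integrate along the two characteristics from $(0,s)$ to infinity. This gives $(\partial_s\mp\partial_t)g(0,s,\omega)=O(\langle s\rangle^{-\sigma'-2})$, and hence
$$g(0,s,\omega)=O(\langle s\rangle^{-\sigma'-1}).$$
The bound extends to $s<0$ by evenness. It extends to all $\omega$ derivatives by commuting with rotations.

For $\theta\in\mathbb S^2$, the Radon inversion formula reads
$$v(0,r\theta)=-\frac1{8\pi^2}\int_{\mathbb S^2}g(0,r\theta\cdot\omega,\omega)\,d\omega=\int_{-1}^1H(rz,z,\theta)\,dz .$$
Here $H(s,z,\theta)$ is a constant times the average of $g(0,s,\cdot)$ over the circle $\omega\cdot\theta=z$. It is $O(\langle s\rangle^{-\sigma'-1})$, and so are its $z$ derivatives for $|z|\le1/2$.

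Expand $H$ in its second argument at $z=0$. A term $z^iH_i(rz,\theta)$ with $i<\sigma'$ contributes
$$r^{-i-1}\int_{\mathbb R}s^iH_i\,ds+O(r^{-\sigma'-1}).$$
The Taylor remainder and the region $|z|\ge1/2$ contribute $O(r^{-\sigma'-1})$. Therefore
$$v(0,r\theta)=\sum_{2\le j<\sigma'+1}c_j(\theta)r^{-j}+O(r^{-\sigma'-1}).$$
There is no term with $j=1$, because $v\in\mathcal O^{1+\sigma}$.

The same argument applies to $S^iv$, since $\Box S=(S+2)\Box$. So the expansion may be differentiated by $r\partial_r$. As $\partial S=(S+1)\partial$, we obtain $\partial\tilde w(0,x)=O(r^{-\sigma'-1})$, and then $\tilde w(0,x)=O(r^{-\sigma'})$.

Also $\Box\tilde w\in\mathcal O^{\sigma'+2}$. The formulas of Kirchhoff and Duhamel give
$$|\tilde w|\lesssim\eta^{-\sigma'-2}r^{-\sigma'}\qquad\text{for }|t|\le(1-\eta)r.$$
Now apply Lemma 5.1. ∎

### 5.2. The expansion

Let $\mathcal A$ be the space of finite sums of terms $r^{-j}(\log r)^ic(X/r)$. Here $j\ge1$ and $i\ge0$ are integers, and $c$ is smooth on $D\cap\{r=1\}$. We call $j$ the *order* of the term. Differentiation raises the order by one.

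**Proposition 5.3.** *For every $\sigma$ we have $\phi\in\mathcal A+\mathcal O^\sigma$.*

*Proof.* Suppose $\phi=\phi_0+\rho$ with $\phi_0\in\mathcal A$, $\rho\in\mathcal O^\sigma$ and $\sigma\ge\sigma_0$. This holds initially with $\phi_0=0$ and $\sigma=\sigma_0$.

Evaluate the partial derivatives of $F$ on a function in $\mathcal O^{\sigma_0}$. By (2.2), the derivative in $\phi$ belongs to $\mathcal O^{2+2\delta}$ and the derivative in $\partial\phi$ belongs to $\mathcal O^{1+2\delta}$. Using also the Taylor expansion of $F(\phi_0,\partial\phi_0)$, we obtain
$$\Box\phi\in F_0+\mathcal O^{\sigma+2+2\delta},$$
where $F_0\in\mathcal A$ has only terms of order at least five.

Choose a nonzero polynomial $\mathsf p$, with roots at negative integers, such that $\mathsf p(S)\phi_0=0$ and $\mathsf p(S+2)F_0=0$. Then $w=\mathsf p(S)\phi$ satisfies $w\in\mathcal O^\sigma$ and $\Box w\in\mathcal O^{\sigma+2+2\delta}$.

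By Lemma 5.2, there is another polynomial $\tilde{\mathsf p}$, with roots at negative integers, such that $\tilde{\mathsf p}(S)\phi\in\mathcal O^{\sigma''}$ for some non-integer $\sigma''>\sigma+\delta$. Solving this Euler equation along the rays through the origin gives $\phi\in\mathcal A+\mathcal O^{\sigma''}$. We now iterate. ∎

Let $[\phi]_M$ be the sum of the terms of order at most $M$ in the expansion. Let $\|[\phi]_M\|$ be the sum of the sup norms of its coefficients. These coefficients are successive limits along rays, so $\|[\phi]_M\|$ is a Borel function of the confined solution $\phi$.

### 5.3. The action of translations

**Proposition 5.4.** *Let $X_n=(t_n,x_n)$, with $t_n\to\infty$ and $x_n/t_n\to\ell$. Suppose that for every $M$ the sequence $\|[\tau_{X_n}\phi]_M\|$ has a bounded subsequence. Then $w=(\partial_t+\ell\cdot\nabla)\phi$ belongs to $\mathcal O^\sigma$ for all $\sigma$.*

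*Proof.* Fix $M$ and pass to the subsequence. By Taylor's formula and Proposition 4.3, for $Y\in\mathbb R^{1+3}$,
$$[\tau_Y\phi]_M=\sum_{i<M}\frac1{i!}\big[(Y\cdot\partial)^i\phi\big]_M .$$
Thus translations act by the matrices $e^{Y\cdot\partial}$ on the finite dimensional space spanned by the truncations $[\partial^k\phi]_M$.

Define the decreasing sequence of subspaces
$$V_j=\{Y:[Y\cdot\partial\phi]_j=0\},\qquad V_1=\mathbb R^{1+3}.$$
We show by induction on $j\le M$ that $\operatorname{dist}(X_n,V_j)$ is bounded.

Suppose $X_n=Y_n+O(1)$ with $Y_n\in V_{j-1}$. Bounded translations act by bounded matrices, so $[\tau_{Y_n}\phi]_j$ is bounded. For $Y\in V_{j-1}$, all terms of $Y\cdot\partial\phi$ have order at least $j$. Hence all terms of $(Y\cdot\partial)^2\phi$ have order greater than $j$, and
$$[\tau_Y\phi]_j=[\phi]_j+[Y\cdot\partial\phi]_j .$$
The last term is linear in $Y\in V_{j-1}$, with kernel $V_j$. So $\operatorname{dist}(Y_n,V_j)$ is bounded, which closes the induction.

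Dividing by $t_n$ gives $(1,\ell)\in V_M$. Since $M$ is arbitrary, the expansion of $w$ vanishes. ∎

## 6. Unique continuation from infinity

**Proposition 6.1.** *If $w=(\partial_t+\ell\cdot\nabla)\phi$ belongs to $\mathcal O^\sigma$ for all $\sigma$, then $w\equiv0$.*

*Proof.* By Lemma 5.1, $w$ and its derivatives decay faster than every power of $r$ in $\{r\ge|t|-1\}$. In the same region, by Proposition 5.3 and Lemma 5.1, $\phi$ satisfies the $\mathcal O^\sigma$ bounds for all $\sigma<1$. Differentiating the equation and using (2.2), we obtain there
$$|\Box w|\lesssim\langle r\rangle^{-2}|\partial w|+\langle r\rangle^{-3}|w|.\tag{6.1}$$

Introduce coordinates $(y,\theta)$ by
$$r+1=e^y\cosh\theta,\qquad t=e^y\sinh\theta.$$
Fix $y_0>0$. In $\{y\ge y_0\}$ we have $r\gtrsim e^y$ and $r\ge|t|-1$. For $\psi=rw$,
$$e^{2y}r\,\Box w=\mathcal L\psi:=(\partial_y^2-\partial_\theta^2+b\Delta_\omega)\psi,\qquad b=\frac{e^{2y}}{r^2},\qquad\partial_yb=-\frac{2b}r .$$
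Write $|\tilde\partial\psi|^2=|\psi_y|^2+|\psi_\theta|^2+b|\nabla_\omega\psi|^2$. Since $|\partial_t\psi|+|\partial_r\psi|\lesssim re^{-2y}|\tilde\partial\psi|$, inequality (6.1) becomes
$$|\mathcal L\psi|\lesssim r^{-1}\big(|\tilde\partial\psi|+|\psi|\big).\tag{6.2}$$

Let $h=\gamma(y+e^{-y})$, with $\gamma$ large. We claim that for every rapidly decaying $\psi$ supported in $\{y\ge y_0\}$,
$$\gamma\int r^{-1}e^{2h}\big(|\tilde\partial\psi|^2+\gamma^2|\psi|^2\big)\lesssim\int e^{2h}|\mathcal L\psi|^2.\tag{6.3}$$
All integrals are with respect to $dy\,d\theta\,d\omega$.

Put $v=e^h\psi$. Then $e^h\mathcal L\psi=\mathcal L_sv+\mathcal L_av$, where
$$\mathcal L_s=\mathcal L+(h')^2,\qquad\mathcal L_a=-2h'\partial_y-h''.$$
Integration by parts gives
$$2\int\mathcal L_sv\cdot\mathcal L_av=\int4h''|v_y|^2+\big(4(h')^2h''-h''''\big)|v|^2+\frac{4h'}r\,b|\nabla_\omega v|^2 .$$
Here $h'\sim\gamma$ and $h''=h''''=\gamma e^{-y}\gtrsim\gamma/r$. Hence the right side of (6.3) controls
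$$\int|\mathcal L_sv|^2+\gamma\int r^{-1}\big(|v_y|^2+b|\nabla_\omega v|^2+\gamma^2|v|^2\big).\tag{6.4}$$

To recover $v_\theta$, multiply $\mathcal L_sv$ by $v/r$ and integrate by parts. The second derivatives of $1/r$ in $(y,\theta)$ are $O(1/r)$, so
$$\int r^{-1}|v_\theta|^2\lesssim\int r^{-1}\big(|v||\mathcal L_sv|+|v_y|^2+b|\nabla_\omega v|^2+|v|^2\big).$$
After multiplication by $\gamma$, the right side is bounded by (6.4). This proves (6.3).

Apply (6.3) to $\chi(y)rw$, where $\chi=0$ for $y\le y_0$ and $\chi=1$ for $y\ge2y_0$. By (6.2), the part of the right side in $\{y\ge2y_0\}$ is absorbed for large $\gamma$. The remaining part is $O(e^{2h(2y_0)})$. Since $h$ is increasing, letting $\gamma\to\infty$ shows that $w=0$ for $y>2y_0$.

As $y_0$ is arbitrary, $w$ has zero Cauchy data at $t=0$. It solves a linear wave equation with smooth coefficients, so $w\equiv0$. ∎

## 7. The proof of the main theorem

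### 7.1. Invariant measures

We use the following form of Atkinson's theorem [A]. Let $\mathsf T$ be an ergodic automorphism of a probability space, and let $f$ be real and integrable with mean zero. Let $B$ have positive measure and let $\eta>0$. Then for almost every $\psi\in B$ there are infinitely many $j>0$ such that $\mathsf T^j\psi\in B$ and $|\sum_{i<j}f(\mathsf T^i\psi)|<\eta$.

**Theorem 7.1.** *Let $\nu$ be a Radon measure on $\mathcal K\setminus\{0\}$ that is invariant under all space-time translations and satisfies $\int|\partial\psi(0,0)|^2\,d\nu(\psi)<\infty$. Then $\nu$-almost every $\psi$ is a soliton.*

*Proof.* By Section 2.4 we may assume $\Gamma=0$.

*Step 1: reduction to a probability space.* By Corollary 3.2(a), the density $|\partial\psi(0,x)|^2$ is nonzero. Define the center of $\psi$ by taking the least median of this density in each coordinate. Let $\Sigma$ be the set of solutions with center zero.

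The map $(\psi,x)\mapsto\tau_{(0,x)}\psi$ is a Borel bijection from $\Sigma\times\mathbb R^3$ onto $\mathcal K\setminus\{0\}$. Spatial invariance gives $\nu=\mathbf P\otimes dx$ for some measure $\mathbf P$ on $\Sigma$, and
$$\int_\Sigma\|\partial\psi(0)\|_{L^2}^2\,d\mathbf P=\int|\partial\psi(0,0)|^2\,d\nu<\infty .$$

Let $\mathsf T:\Sigma\to\Sigma$ be translation by unit time followed by recentering. It is invertible and preserves $\mathbf P$. For $\eta>0$, the invariant set $\{\inf_t\|\partial\psi(t)\|_{L^2}\ge\eta\}$ has finite measure. These sets exhaust $\Sigma$ by Corollary 3.2(a). By ergodic decomposition, we may assume that $\mathbf P$ is an ergodic probability measure on one of them.

*Step 2: the mean velocity.* Choose $\mu_1\ll\min(\eta,\mu_0)$. For large $R\geq 1$, the set
$$B=\{\psi\in\Sigma:\|\partial\psi(0)\|_{L^2(|x|>R)}\le\mu_1\}$$
has positive measure. Let $\mathsf T_B$ be the first return map to $B$, which is ergodic. Write $\mathsf T_B^j\psi=\tau_{(t_j,x_j)}\psi$ for $j\in\mathbb Z$.

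We have $|x_1|\le t_1+2R$. Otherwise $B(x_1,R)$ would lie in $\{|x|>R+t_1\}$. Lemma 3.1 would then give $\|\partial\psi(t_1)\|_{L^2}\lesssim\mu_1$, which is impossible.

By Kac's lemma, $t_1$ is integrable, and hence so is $x_1$. The ergodic theorem gives constants $\bar t>0$ and $\ell\in\mathbb R^3$ such that, almost surely,
$$(t_j,x_j)/j\to\bar t\,(1,\ell)\qquad\text{as }j\to\pm\infty .$$

*Step 3: $|\ell|<1$.* Suppose $|\ell|\ge1$, and let $\omega=\ell/|\ell|$. Let $E(\psi,a)$ be the energy of $\psi(0)$ in $\{x\cdot\omega>a\}$. It is continuous in $a$ and decreases from a positive number to zero. So there are $a<a'$, $c>0$ and a set $B'\subset B$ of positive measure on which
$$E(\psi,a)\le\mu_0^2,\qquad E(\psi,a')\ge c .$$

The function $x_1\cdot\omega-t_1$ has nonnegative mean. Hence, for almost every $\psi\in B'$, there are infinitely many $j>0$ with
$$\mathsf T_B^j\psi\in B'\qquad\text{and}\qquad x_j\cdot\omega-t_j>a-a'.$$
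This follows from the ergodic theorem if the mean is positive, and from Atkinson's theorem if it is zero. For these $j$, the energy of $\psi(t_j)$ in $\{x\cdot\omega>a+t_j\}$ is at least $c$. This contradicts Lemma 3.1.

*Step 4: confinement.* Let $0<\mu\le\mu_0$. For large $R'$, the set of $\psi\in B$ with $\|\partial\psi(0)\|_{L^2(|x|>R')}\le\mu$ has positive measure. Almost every orbit visits this set with positive frequency in both time directions. So, as $t\to\pm\infty$, there is a visit with
$$t_j=t+o(|t|),\qquad x_j=\ell t+o(|t|).$$
By Lemma 3.1, the energy of $\psi(t)$ outside $B(x_j,R'+|t-t_j|)$ is $O(\mu^2)$. Letting $\mu\to0$ along a sequence shows that almost every $\psi\in B$ is confined, with any $\kappa_0\in(\max(|\ell|,1/2),1)$.

*Step 5: rigidity.* For each $M$, the function $\|[\psi]_M\|$ is measurable and almost everywhere finite on $B$. By Poincaré recurrence, $\|[\mathsf T_B^j\psi]_M\|$ almost surely has a bounded subsequence as $j\to+\infty$.

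Propositions 5.4 and 6.1 give $(\partial_t+\ell\cdot\nabla)\psi=0$ for almost every $\psi\in B$. By ergodicity, this holds for almost every $\psi\in\Sigma$. ∎

### 7.2. Proof of Theorem 2.1

Multiply $\phi$ by a cutoff in time that vanishes near $t=0$, and extend it by zero. Let $\mathcal X$ be the union of $\mathcal K$ and the closure of the set of translates of $\phi$ in $C^\infty_{loc}$. This is a compact metric space. Every limit of translates with $t\to\infty$ belongs to $\mathcal K$.

On $\mathcal X\setminus\{0\}$ define the measures
$$\int g\,d\nu_T=\frac1T\int_{\sqrt T}^T\int_{\mathbb R^3}g(\tau_{(t,x)}\phi)\,dx\,dt .$$
For a compact subset of $\mathcal X\setminus\{0\}$ there are $\rho,c>0$ such that each of its elements satisfies $\int_{|Y|\le\rho}|\psi|^6\ge c$. Since $\phi\in L^\infty L^6$, the measures $\nu_T$ are uniformly bounded on compact sets.

Every vague limit $\nu$, as $T\to\infty$, is translation invariant and supported in $\mathcal K$. It also satisfies $\int|\partial\psi(0,0)|^2d\nu\le A_0^2$. By Theorem 7.1, it is carried by $\mathcal Q$. Therefore $\nu_T(\mathcal N_j)\to0$ for each of the compact sets
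$$\mathcal N_j=\{\psi\in\mathcal X:\operatorname{dist}(\psi,\mathcal Q)\ge1/j\}.$$

Let $\mathcal E_j$ be the set of times $t$ such that $\tau_{(t,x)}\phi\in\mathcal N_j$ for some $x$. By uniform continuity, we then have $\tau_{(t,x')}\phi\in\mathcal N_{2j}$ for all $x'$ in a ball of radius depending only on $j$. Hence
$$T^{-1}|\mathcal E_j\cap[\sqrt T,T]|\lesssim_j\nu_T(\mathcal N_{2j})\to0 .$$
If $T_j\to\infty$ fast enough, the set $\mathcal E=\bigcup_j\big(\mathcal E_j\cap[T_j,\infty)\big)$ has density zero. Since $\mathcal Q$ is closed, (i) follows.

For (ii), take $t_n\to\infty$ outside $\mathcal E$. Suppose that, along a subsequence, we have found points $x_n^1,\dots,x_n^J$ with diverging mutual distances such that each $\tau_{(t_n,x_n^j)}\phi$ converges to a soliton. We start with $J=0$.

Subtract the translated solitons from $(\phi,\partial_t\phi)(t_n)$. If the difference does not tend to zero uniformly, it stays away from zero at some points $x_n^{J+1}$, along a subsequence. These points diverge from the previous ones. Solitons tend to zero at spatial infinity, so a subsequence of $\tau_{(t_n,x_n^{J+1})}\phi$ has a nonzero limit. By (i), this limit is a soliton.

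The energies of the solitons add up to at most $A_0^2$. By Corollary 3.2(b), the process stops after a bounded number $J_0$ of steps.

Now, for $t\notin\mathcal E$, take the infimum over all configurations of at most $J_0$ solitons of the quantity in (ii) with $k=0$, plus $\sum_{i\ne j}|x_i-x_j|^{-1}$. We have shown that this infimum tends to zero. Choosing near minimizers proves (ii) for $k=0$. Interpolation with (2.1) gives all $k$. ∎

### 7.3. Proof of Theorem 2.3

Limits of $\tau_{(t_n,x_n)}\phi$ with $t_n\to\infty$ and $|x_n|\to\infty$ belong to $\mathcal K$. Define $\nu_{T,\rho}$ like $\nu_T$, but integrating only over $|x|\ge\rho$. We claim that
$$\lim_{\rho\to\infty}\limsup_{T\to\infty}\nu_{T,\rho}(\mathcal N_j)=0.$$

Otherwise $\nu_{T_n,\rho_n}(\mathcal N_j)\ge c>0$ for some $T_n,\rho_n\to\infty$. Divide $\{\rho_n/2<|x|<\rho_n\}$ into shells of width $\sqrt{\rho_n}$. On one of them, the average of $\int|\phi|^6dx$ over $0\le t\le2T_n$ is $O(\rho_n^{-1/2})$. Replace $\rho_n$ by the middle radius of that shell, which only increases the measure.

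The boundary then contributes nothing in the limit, so every vague limit is translation invariant. It is supported in $\mathcal K$ and gives $\mathcal N_j$ mass at least $c$. This contradicts Theorem 7.1.

As in Section 7.2, we can now choose $\rho_j$ and $T_j$ with the following property. The set $\mathcal E_j$ of times at which $\tau_{(t,x)}\phi\in\mathcal N_j$ for some $|x|\ge\rho_j$ satisfies
$$|\mathcal E_j\cap[0,T]|\le2^{-j}\varepsilon T\qquad\text{for }T\ge T_j.$$
Take $\mathcal E=\bigcup_{j\ge1}\big(\mathcal E_j\cap[T_j,\infty)\big)$. ∎

## 8. Sharpness

We prove Theorem 2.2 by constructing a soliton whose velocity oscillates slowly enough that it radiates only finite energy.

*The source.* On the torus $\mathbb T^2$, with coordinates $\sigma=(\theta,\vartheta)$, consider the flow
$$\theta'=\tfrac\varepsilon2\sin\vartheta,\qquad\vartheta'=-\varepsilon(1-\cos\vartheta).$$
It has the orbit $\theta=\frac12\log(1+\varepsilon^2t^2)$, $\cot(\vartheta/2)=\varepsilon t$. Along this orbit, $|\sigma^{(j)}(t)|\lesssim\langle t\rangle^{-j}$ for $j\ge1$.

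Let $z(t)$ solve $z'=\varepsilon\cos\theta\,e_1$ with $z(0)=0$. Put
$$\mathsf q(\sigma)=(1,\cos\theta,\sin\theta,\cos\vartheta,\sin\vartheta).$$
Let $f\ge0$ be smooth, radial and supported in the unit ball, with $f(0)>0$. For $\varepsilon<1/2$ define $\phi=(\phi^0,\dots,\phi^4)$ by
$$\phi(t,x)=\int\frac{\mathsf q(\sigma(t-|y|))\,f(x-y-z(t-|y|))}{4\pi|y|}\,dy .$$
Then $\Box\phi=-\mathsf q(\sigma(t))f(x-z(t))$.

*The equation.* Since the flow is autonomous, $\phi(t,x)=\Psi_\varepsilon(\sigma(t),x-z(t))$ for a function $\Psi$ that is smooth in $(\varepsilon,\sigma,x)$. We have $\Psi_0=\mathsf q(\sigma)h(x)$, where $h$ is the Newtonian potential of $f$. Also $\Psi^0_\varepsilon\lesssim1/|x|$, uniformly in $\varepsilon$.

The function $h$ is positive, has negative radial derivative for $x\ne0$, and has a nondegenerate maximum at zero. So $(\Psi_0,\nabla h)$ is an injective immersion of $\mathbb T^2\times\mathbb R^3$ into $\mathbb R^8$.

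Choose $c>0$ and $\rho>1$ so that, for all small $\varepsilon$, we have $\Psi^0_\varepsilon>c$ for $|x|\le1$ and $\Psi^0_\varepsilon<c/2$ for $|x|\ge\rho$. Fix $\varepsilon>0$ so small that $(\Psi_\varepsilon,\nabla\Psi^0_\varepsilon)$ embeds $\mathbb T^2\times\overline B(0,\rho)$.

Regard $-\mathsf q(\sigma)f(x)$ as a function on the image, and extend it smoothly to $\mathbb R^8$. Multiply it by a cutoff that equals one for $\phi^0\ge c$ and zero for $\phi^0\le c/2$. We obtain a smooth function $F$, vanishing near the origin, such that
$$\Box\phi=F(\phi,\nabla\phi^0).$$

*Boundedness.* The spatial Fourier transform of $\partial\phi(t)$ is a bounded combination of the two expressions
$$\hat f(\xi)\int_{-\infty}^te^{\pm i(t-s)|\xi|-i\xi\cdot z(s)}\,\mathsf q(\sigma(s))\,ds .$$
These are understood with a smooth cutoff in the distant past, and the following bounds are uniform as the cutoff is removed.

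The derivative of the phase in $s$ has size at least $|\xi|/2$. One integration by parts gives a boundary term $O(|\xi|^{-1})$, and $|\xi|^{-1}$ times an integral with amplitude $O(\langle s\rangle^{-1})$. The derivative of this amplitude is $O(\langle s\rangle^{-2})$. Integrating by parts again in the region $|s|\ge1/|\xi|$, we find
$$|\widehat{\partial\phi}(t,\xi)|\lesssim|\hat f(\xi)|\,|\xi|^{-1}\log(2+1/|\xi|),$$
uniformly in $t$. This gives (2.1) for every $\delta<1/2$.

*The collisions.* Adjoin the component $W=(1+|x|^2/3)^{-1/2}$, which solves $\Box W=-W^5$. Then $(\phi,W)$ is a bounded solution of a system satisfying (1.2).

Since $t\theta'=1+O(t^{-2})$, differentiation shows that
$$z(t)\cdot e_1=\frac{\varepsilon t}2(\cos\theta+\sin\theta)+O(1)\qquad\text{as }t\to\infty .$$
So there are times $t_n\to\infty$ with $z(t_n)=0$ and $\theta(t_n)\to-\pi/4$ modulo $2\pi$.

As $\sigma'\to0$, the translates $\tau_{(t_n,0)}(\phi,W)$ converge to
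$$\big(Q(x-\ell t),W(x)\big),\qquad Q\ne0,\quad\ell=\varepsilon e_1/\sqrt2.$$
The two components have different velocities, so this limit is not a traveling wave and its Cauchy data are not those of a soliton. Thus (i) and (ii) fail along $t_n$.

Finally, the soliton centered at $z(t)$ has velocity $\varepsilon\cos\theta(t)\,e_1$. Its limit points fill the segment $[-\varepsilon,\varepsilon]e_1$. ∎

## References

[A] G. Atkinson, Recurrence of co-cycles and random walks, *J. London Math. Soc.* (2) 13 (1976).

[AS] S. Alexakis and V. Schlue, Non-existence of time-periodic vacuum spacetimes, arXiv:1504.04592.

[ASS] S. Alexakis, V. Schlue and A. Shao, Unique continuation from infinity for linear waves, arXiv:1312.1989.

[C] D. Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data, *Comm. Pure Appl. Math.* 39 (1986).

[CDKM] C. Collot, T. Duyckaerts, C. Kenig and F. Merle, On classification of non-radiative solutions for various energy-critical wave equations, arXiv:2211.16085.

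[CHS1] X. Chen, J. Holmer and S. Shen, Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences, arXiv:2612.11685.

[CHS2] X. Chen, J. Holmer and S. Shen, A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation, arXiv:2611.17291.

[CL] R. Côte and C. Laurent, On the set of non radiative solutions for the energy critical wave equation, arXiv:2406.14932.

[DJKM] T. Duyckaerts, H. Jia, C. Kenig and F. Merle, Soliton resolution along a sequence of times for the focusing energy critical wave equation, *Geom. Funct. Anal.* 27 (2017).

[DKM] T. Duyckaerts, C. Kenig and F. Merle, Solutions of the focusing nonradial critical wave equation with the compactness property, *Ann. Sc. Norm. Super. Pisa* 15 (2016).

[F] H. Furstenberg, A note on Borel's density theorem, *Proc. Amer. Math. Soc.* 55 (1976).

[HL] D. Hundertmark and Y.-R. Lee, Decay estimates and smoothness for solutions of the dispersion managed non-linear Schrödinger equation, *Comm. Math. Phys.* 286 (2009).

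[K] S. Klainerman, The null condition and global existence to nonlinear wave equations, *Lectures in Appl. Math.* 23 (1986).

[KT] M. Keel and T. Tao, Endpoint Strichartz estimates, *Amer. J. Math.* 120 (1998).

[LO] J. Luk and S.-J. Oh, Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions, preprint, 2024.

[LP] P. Lax and R. Phillips, *Scattering Theory*, Academic Press, 1967.

[LT] S. Looi and M. Tohaneanu, Global existence and pointwise decay for nonlinear waves under the null condition, preprint, 2022.

[S] D. Solmon, Asymptotic formulas for the dual Radon transform and applications, *Math. Z.* 195 (1987).

[T] T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schrödinger equations, arXiv:math/0611402.
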